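\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\av}[1]{\big[\!\big[#1\big]\!\big]}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\fix}{fix}

\title[Random covers and Berry's conjecture]{Random covers of compact surfaces and Berry's conjecture down to the mean spacing, up to logarithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

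\begin{document}
\begin{abstract}
Let $X_n$ be a uniformly random cover of degree $n$ of a compact hyperbolic surface. We prove that the smooth count of Laplace eigenvalues in a window of width $1/L$ has Gaussian fluctuations with the GOE variance whenever $(\log n)^C\le L\le n/(\log n)^C$. The mean level spacing is of order $1/n$, so this range is optimal up to logarithms. With an irreducible unitary twist the variance is GOE or GUE according to whether the character is real. Naud obtained these variances by letting $n\to\infty$ first and $L\to\infty$ afterwards. We also obtain the same law on a single typical cover, by averaging over the energy, and a Weyl law with polylogarithmic remainder. The proof replaces the trace formula by a measure preserving surgery along long closed geodesics.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}

Berry \cite{Berry} predicted that, for a classically chaotic system, the number of energy levels in a short window fluctuates as it does for a large random matrix. The relevant ensemble is the GOE in the presence of time reversal symmetry and the GUE otherwise. The prediction extends down to the mean level spacing, where it meets the conjecture of Bohigas, Giannoni and Schmit \cite{BGS}. Rudnick \cite{Rudnick} found the GOE variance for Weil--Petersson random surfaces, and Naud \cite{Naud} found both variances for random covers. In these theorems the volume tends to infinity while the window is fixed, so the number of eigenvalues in the window is proportional to the volume. Here we work in Naud's model and treat windows containing as few as a power of $\log n$ eigenvalues.

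Let $X=\Gamma\backslash\H$ be a compact connected orientable hyperbolic surface, of area $|X|$. Choose $\phi$ uniformly in $\mathrm{Hom}(\Gamma,\mathcal S_n)$, and let $X_n=\Gamma\backslash(\H\times[n])$ be the associated cover. Fix an irreducible unitary representation $\rho:\Gamma\to U(V)$ of dimension $N$. Let $H$ be the Laplacian on $X_n$ twisted by $\rho$; the case $\rho=1$ is the ordinary Laplacian. We write $\lambda_j=\frac14+r_j^2$ for the \emph{new} eigenvalues of $H$, those not lifted from $X$. For a real test function $\psi$, the centered smooth count is
$$S_n(\alpha,L)=\sum_{r_j\ge0}\psi(L(r_j-\alpha))-\frac{N(n-1)|X|}{2\pi}\int_0^\infty\psi(L(r-\alpha))\,r\tanh(\pi r)\,dr .$$
With $\widehat\psi(k)=\frac1{2\pi}\int\psi(x)e^{-ikx}dx$, the random matrix variances are
$$\Sigma^2_{\rm GUE}(\psi)=\int_\R|k|\,|\widehat\psi(k)|^2dk,\qquad \Sigma^2_{\rm GOE}(\psi)=2\Sigma^2_{\rm GUE}(\psi).$$
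Let $\Sigma_\rho^2(\psi)$ be $\Sigma^2_{\rm GOE}(\psi)$ if $\tr\rho$ is real valued, and $\Sigma^2_{\rm GUE}(\psi)$ otherwise.

\begin{thm}\label{main}
For every compact interval $I\subset(0,\infty)$ there is $C=C(X,\rho,I)$ with the following property. Let $\psi\in C_c^\infty(\R)$ be real, and let $L=L(n)$ satisfy
$$(\log n)^C\le L\le \frac n{(\log n)^C}.$$
For distinct $\alpha_1,\dots,\alpha_m\in I$, the variables $S_n(\alpha_1,L),\dots,S_n(\alpha_m,L)$ converge jointly in law to independent centered Gaussians of variance $\Sigma^2_\rho(\psi)$. If moreover $L\ge n^\epsilon$ for some $\epsilon>0$, then $\psi$ may be any real Schwartz function.
\end{thm}

Berry's formulation concerns one system and an average over the energy. In that form we obtain the following.

\begin{thm}\label{main2}
Under the same assumptions, let $Z$ be a centered Gaussian of variance $\Sigma^2_\rho(\psi)$. For every bounded continuous $\Theta$,
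$$\frac1{|I|}\int_I\Theta(S_n(\alpha,L))\,d\alpha\longrightarrow\E\,\Theta(Z)\quad\text{in probability.}$$
\end{thm}

The proof also controls sharp counts.

\begin{thm}\label{main3}
For every compact interval $I\subset(0,\infty)$ there is $C$ such that, with probability tending to one,
$$\Big|\#\{j:r_j\in I\}-\frac{Nn|X|}{2\pi}\int_Ir\tanh(\pi r)\,dr\Big|\le(\log n)^C .$$
\end{thm}

These results compare with earlier work as follows.
\begin{itemize}
\item In the iterated limit $n\to\infty$, $L\to\infty$, the variance is due to Naud \cite{Naud}. The central limit theorem and the energy average are due to Maoz \cite{Maoz}, and Moy \cite{Moy} treated variable curvature. For the Weil--Petersson model see \cite{Rudnick,RW}.
\item Kim and Tao \cite{KT} proved a Weyl law with remainder $O(n^{1-a})$ for a small $a>0$, uniformly in the interval, by the polynomial method of \cite{CGTV,MPvH}. They point out that this method allows $L$ to be a small power of $n$.
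\item Our use of switchings to study Green functions comes from random regular graphs \cite{BHY,HY}, where it has recently led to bulk universality \cite{HHW}. The deduction of a central limit theorem from an identity for Green functions follows a standard pattern \cite{LP,HK}.
\item We do not reach the scale $L\asymp n$ of \cite{BGS}. Also, Theorem \ref{main} is a convergence in law. It gives convergence of the variance after an event of probability $o(1)$ is discarded, and we do not bound the contribution of that event. Eigenvalues below $1/4$ are left out of $S_n$, since $\psi$ is only defined on $\R$.
\end{itemize}

The trace formula for a window of width $1/L$ involves about $e^L$ closed geodesics, and we do not use it. The edge switchings used for graphs are not available either, since they violate the surface relation. Instead we cut $X_n$ along two disjoint closed geodesics lying over the same geodesic of $X$, and glue crosswise. This preserves the uniform measure on covers. Such pairs of length $(\log n)^4$ are equidistributed, and switching along one of them replaces a half-plane by a half-plane at a random position. It follows that waves arriving from opposite sides of a geodesic are nearly uncorrelated. A deterministic lemma on $\H$ converts this into estimates on the Green function.

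In \S2 we collect three facts about random covers. The surgery is constructed in \S3, and \S4 contains the deterministic analysis. In \S5 we prove a local law. The theorems are proved in \S6.

\section{Random covers in the large $n$ regime}

We enlarge $I$ slightly once and for all. Constants $c,C>0$ depend only on $X,\rho,I$ and the test functions, and exponents depend only on $X,\rho,I$. For a large constant $A$, set
$$\ell=(\log n)^4,\quad D_0=(\log n)^3,\quad Q=(\log n)^A,$$
$$R=\tfrac1{100}\log Q,\quad R_0=\tfrac1{100}R,\quad \delta=e^{-R_0/4}.$$
We write $u\lesssim v$, or $u=\tO(v)$, if $|u|\le(\log n)^Cv$ for large $n$, with $C$ \emph{independent of $A$}. Thus $\tO(Q^{-c})$ tends to zero once $A$ is large. Quantities that are $O(n^{-k})$ for all $k$ are called negligible and are usually omitted. We let $\G=\mathrm{PSL}_2(\R)$, with geodesic flow $a_t$ and base point $o\in\H$, and we give $\Gamma\backslash\G$ its invariant probability measure. The stabilizer of $i\in[n]$ is $\Gamma_i$.

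\begin{lem}\label{fix}
If $\gamma\ne1$ has word length $\tO(1)$, then $\E\fix\phi(\gamma)\lesssim1$. If moreover $\gamma$ is not a proper power, then $\E\fix\phi(\gamma)=1+\tO(1/n)$.
\end{lem}
\begin{proof}
By \cite[Theorem 1.7]{MPvH}, for $q\ge|\gamma|$ and $n\ge Cq^C$,
$$\Big|\E\fix\phi(\gamma)-\sum_{k<q}b_k(\gamma)n^{-k}\Big|\le(Cq)^{Cq}n^{-q}.$$
Here $k\geq0$, and $b_0(\gamma_0^m)$ is the number of divisors of $m$ when $\gamma_0$ is primitive \cite{MP}. Take $q=|\gamma|+\lceil\log n\rceil$. The polynomial $P(x)=\sum_{k<q}b_kx^{k+1}$ is bounded by $2$ at all points $1/m$ with $m\ge q^{C}$. The Markov inequality and its discrete form \cite[\S4]{CGTV} give $|P''|\le q^{C'}$ on $[0,q^{-C'}]$. Now apply Taylor's formula.
\end{proof}

We measure the presence of short loops by
$$\nu_i(x,y)=\sum_{\gamma\in\Gamma_i\setminus\{1\}}e^{-\frac43d(x,\gamma y)},\qquad
\cN=\sum_{D=0}^{\lceil\ell\rceil}\int_{\Gamma\backslash\G}\sum_i\nu_i(go,ga_Do)\,dg .$$
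The function $\nu_i$ is bounded, and changes by a bounded factor when $x$ or $y$ moves a unit distance. By Lemma \ref{fix},
\begin{equation}\label{nu}
\E\avg_i\nu_i(x,y)\lesssim1/n\quad\text{if }d(x,y)\le2\ell,\qquad \E\,\cN\lesssim1 .
\end{equation}

Call $\phi$ \emph{tangle-free} if, for all $x$ and $i$, the elements of $\Gamma_i$ moving $x$ by at most $10R$ commute. They then lie in a cyclic group, so that for all $x,y,i,j$,
\begin{equation}\label{mult}
\#\{\gamma:\ \phi(\gamma)j=i,\ d(x,\gamma y)\le5R\}=O(R).
\end{equation}

\begin{lem}\label{tangle}
The probability that $\phi$ is not tangle-free is $\tO(Q^{1/5}/n)$.
\end{lem}
\begin{proof}
We may take $x$ in a fundamental domain, which leaves $O(e^{20R})=O(Q^{1/5})$ noncommuting pairs to consider. Each pair generates a free group of rank two. Let $u,v$ be independent and uniform in its ball of radius $\lceil10\log n\rceil$. They commute with probability $O(n^{-2})$. If they do not commute, $u^2v^2$ is neither trivial nor a proper power in $\Gamma$. Indeed this holds in free groups \cite{LyS}, and $\Gamma$ is residually free \cite{Bau}.

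The matrix $W=\avg_u\phi(u^2)$ is symmetric and fixes the indicator of every orbit of the pair. So $\Tr W^2\ge1$ always, and $\Tr W^2\ge2$ if the pair has a common fixed point. By Lemma \ref{fix},
$$\E\Tr W^2=\avg_{u,v}\E\fix\phi(u^2v^2)=1+\tO(1/n).$$
Hence a common fixed point has probability $\tO(1/n)$.
\end{proof}

Let $Y_n$ be the cover of $X$ given by the action on ordered pairs $i\ne j$.

\begin{lem}\label{gap}
There is $c_0>0$ such that $\lambda_1(Y_n)\ge c_0$ with probability $1-O(1/n)$.
\end{lem}
\begin{proof}
Let $\mathsf a_1,\mathsf b_1,\dots,\mathsf a_{\mathsf g},\mathsf b_{\mathsf g}$ be standard generators. By the Frobenius formula, the density of $(\sigma_1,\sigma_2)=(\phi(\mathsf a_1),\phi(\mathsf a_2))$ is proportional to
$$\sum_\chi\chi(\sigma_1\sigma_2)\chi(\sigma_1)\chi(\sigma_2)\,\chi(1)^{3-2\mathsf g},$$
summed over irreducible characters of $\mathcal S_n$. The two linear characters contribute $2$. By Cauchy--Schwarz, the rest has $L^1$ norm at most $\sum_{\chi(1)>1}\chi(1)^{-1}$, which is $O(1/n)$ by \cite[Theorem 1.1]{LS}. So we may take $\sigma_1,\sigma_2$ independent and uniform.

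The representation on pairs, with the constants removed, is stable in the sense of \cite{CGTV}. By \cite[Theorem 3.14]{CGTV}, the element $\sigma_1+\sigma_1^{-1}+\sigma_2+\sigma_2^{-1}$ has norm at most $2\sqrt3+\frac1{10}<4$ in it, with probability $1-O(1/n)$. This gives a gap for the Laplacian by \cite{Sunada}.
\end{proof}

We say that a unitary representation of $\Gamma$ \emph{has a gap} if every unit vector orthogonal to the invariants is moved by at least $c$ by some generator. In the induced representation of $\G$, matrix coefficients of vectors that are H\"older under rotations then converge exponentially fast \cite{Ratner}. We refer to this as \emph{mixing}.

If $\lambda_1(Y_n)\ge c$, then $\ell^2([n])$ and $\ell^2([n]^2)$ have a gap. So does $\ell^2([n])\otimes\mathrm{End}\,V$. Indeed, an almost invariant unit vector of $\ell_0^2([n])\otimes\mathrm{End}\,V$ would give, by partial trace, an almost invariant positive operator on $\ell^2_0([n])$ of trace $1$ and rank at most $N^2$. Such an operator is at Hilbert--Schmidt distance at least $c$ from the scalars.

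\section{Closed geodesics and switchings}

\subsection{An equidistribution result}
A frame of $Y_n$ is a class $v=[g,i,j]$ with $g\in\G$. We call $\Gamma g$ its \emph{base frame}, and $i,j$ its first and second \emph{sheets}. A \emph{switch} is a pair $\xi=(v,\tau)$ with $\tau\in[\ell,\ell+1]$ and $va_\tau=v$. Let $\mu$ be the measure on switches given on each closed orbit by $e^{-\tau}$ times arc length.

A function $F(v,\tau)$ is \emph{tame} if it is bounded by $e^{\ell^{0.9}}$ and is Lipschitz with this constant, both in $\tau$ and for the distance $\max_{t\in J}d(va_t,v'a_t)$. Here $J$ is some interval of length $3\ell/4$. Any three points of a closed orbit lie in such a time interval.

\begin{lem}\label{equi}
If $\lambda_1(Y_n)\ge c$ and $F$ is tame, then $\int F\,d\mu$ equals the mean of $F$ over all frames and all $\tau\in[\ell,\ell+1]$, up to $O(e^{-c'\ell})$.
\end{lem}
\begin{proof}
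We follow Margulis \cite{Margulis}. By flow invariance take $J=[0,3\ell/4]$. Let $\epsilon=e^{-\kappa\ell}$ with $\kappa$ small, and let $\mathsf n_x$, $\bar{\mathsf n}_y$ be the unstable and stable horocycle groups. Fix $v$ and consider the transversal $\{v\mathsf n_x\bar{\mathsf n}_y:|x|,|y|\le\epsilon\}$. One of its points has period $\tau$ exactly when
$$v\mathsf n_xa_\tau=v\mathsf n_x\bar{\mathsf n}_{y(1-e^{-\tau})}.$$
Write the product on the right in the order $\bar{\mathsf n}a\mathsf n$, and move the last two factors to the left side. The equation becomes $v\mathsf n_{x'}a_{\tau'}=v\bar{\mathsf n}_{y'}$. The change of variables is a diffeomorphism, with $x'-x=O(e^{-\ell})$ and $y'-y,\ \tau'-\tau=O(\epsilon^2)$. We are therefore counting intersections of an expanded horocycle arc with a weak stable plaque.

Cut the range of $x$ into intervals of length $\epsilon e^{-3\ell/4}$, and that of $\tau$ into intervals of length $\epsilon$. On each cell $F$ is constant up to $O(\epsilon e^{\ell^{0.9}})$. At time $3\ell/4$ the arc has length $\epsilon$. Thicken the arc and the plaque by $\epsilon^2$, and apply mixing for the remaining time. The number of intersections in the cell is
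$$\frac{e^\tau|\Delta x||\Delta y||\Delta\tau|}{\mathrm{vol}}\big(1+O(\epsilon)+O(n^C\epsilon^{-C}e^{-c\ell})\big),$$
where $\mathrm{vol}$ is the volume of the frame bundle of $Y_n$. Sum over the cells and integrate over $v$.
\end{proof}

We apply this lemma to integrands involving at most three times along the orbit, and integrate over those times afterwards. Indicator functions are majorized by Lipschitz functions.

\subsection{Cutting and gluing}
A switch gives two local isometries
$$\iota_1(x)=[gx,i],\qquad\iota_2(x)=[gx,j]$$
from the cylinder $\langle a_\tau\rangle\backslash\H$ to $X_n$. The images of the core are the two \emph{curves} of the switch. We allow up to two \emph{marks}, which are points of $\H$ within $3D_0$ of $o$. The \emph{skeleton} is the union of the core and the segments from $o$ to the marks. A family $\xi=(\xi_1,\dots,\xi_p)$ is \emph{admissible} if its $2p$ maps embed the $2R_0$-neighborhoods of the skeletons disjointly.

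Given an admissible family, cut $X_n$ along all the curves. Glue the left side of each curve to the right side of its partner. Partners have the same parametrized projection to $X$, so the result is a cover of $X$. Covers are labelled by the fiber over a point lying on no closed geodesic, and the labels survive. We obtain a homomorphism $\phi^\xi$.

Name the new curves after their left sides. Then $\xi$ is admissible for $\phi^\xi$, with the same base frames and periods, and switching again restores $\phi$. Hence
\begin{equation}\label{inv}
(\phi,\xi)\mapsto(\phi^\xi,\xi)\ \text{ preserves }\ \mathbb P(d\phi)\,\mu_\phi^{\otimes p}(d\xi)\ \text{ on admissible families.}
\end{equation}

\begin{lem}\label{hardy}
If $\lambda_1(Y_n)\ge c_0$ and $\xi$ is admissible, then the pair cover of $\phi^\xi$ has $\lambda_1\ge c$, with $c$ independent of $p$.
\end{lem}
\begin{proof}
Let $f(x,x')$ be a function on the new pair cover with mean zero, norm one and energy $e$. The function $F(x)=(\sum_{x'}|f(x,x')|^2)^{1/2}$ on the new surface has norm one and energy at most $e$. The spectrum of a hyperbolic cylinder starts at $1/4$. Applying this to $F$ times a cutoff of slope $O(1/R_0)$ shows that $F^2$ has mass $O(e+R_0^{-2})$ within distance $2$ of the curves. The same holds in the second variable.

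Now multiply $f$, in each variable, by a cutoff vanishing near the curves. We get a function on the old pair cover with energy $O(e+R_0^{-2})$, at squared distance $O(e+R_0^{-2})$ from $f$. Thus $e+R_0^{-2}\ge c$, and $R_0\to\infty$.
\end{proof}

Let $B$ be uniform in $[e^{R_0},2e^{R_0}]$ and independent of $\phi$. Define
$$\cG=\{\lambda_1(Y_n)\ge c_0,\ \phi\text{ is tangle-free},\ \cN\le B\}.$$
By \S2, $\mathbb P(\cG)\to1$. The probability of leaving $\cG$ in one switch is much smaller than $\mathbb P(\cG^c)$.

\begin{lem}\label{exit}
For any marks and any tame probability density $\beta$ on the base frames,
$$\E\Big[1_\cG\int1\{\xi\text{ is not admissible, or }\phi^\xi\notin\cG\}\,\beta\,d\mu\Big]\lesssim Q^{1/5}/n .$$
\end{lem}
\begin{proof}
If $\iota_1$ is not injective on the neighborhood, then $\nu_i(gx,gy)\ge ce^{-6R_0}$ for two points $x,y$ in a unit net of the lifted skeleton. The same holds for $\iota_2$. By Lemma \ref{equi} and \eqref{nu}, this contributes $\tO(e^{6R_0}/n)$. Since the second sheet is uniform given the first, the two neighborhoods meet with probability $\tO(e^{4R_0}/n)$.

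For the remaining pairs we use \eqref{inv} and integrate from the side of $\phi^\xi$. There Lemma \ref{equi} applies, by Lemma \ref{hardy}. The first two conditions in $\cG$ contribute $\tO(Q^{1/5}/n)$ by Lemmas \ref{tangle} and \ref{gap}.

Finally, $\cN$ is a weighted count of loops made of two geodesic segments, and loops longer than $3\ell$ are negligible. A loop survives a switch unless it meets one of the curves, which has probability $\tO(1/n)$. So the positive part of the decrease of $\cN$ has expectation $\tO(\E\cN/n)=\tO(1/n)$. This bounds the probability that $B$ lies between the two values of $\cN$.
\end{proof}

\section{Green functions and half-planes}

\subsection{Kernels}
Write $z=s(1-s)$ and $M=n|\Im z|$. We work in the domain
$$\mathcal D=\{\,|\Im s|\in I,\ \ 1/2<\Re s\le2,\ \ M\ge Q\,\}.$$
Let $\cR=(H-z)^{-1}$, and let $\cR^0$ be the resolvent of $\H$. At distance $d\ge1$ the kernel of $\cR^0$ is $c(s)e^{-sd}(1+O(e^{-d}))$. This expansion may be differentiated, and it is smooth in $s$ up to $\Re s=1/2$. We denote the spherical function by $\Phi_s(x,y)$. Primed objects refer to a second parameter $z'=s'(1-s')$.

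To remove the singularity on the diagonal, let $q(\Delta)$ be the square of a real smooth radial convolution, with kernel $q(x,y)$ supported in $d(x,y)<1$. Choose the support so small that $|q(z)|\ge c$ on $\mathcal D$. Put
$$G=q(H)\cR/q(z),\qquad G^0=q(\Delta)\cR^0/q(z).$$
The operator $q(\Delta)/q(z)$ fixes solutions of $(\Delta-z)u=0$. In particular, $G$ and $\cR$ agree at distance at least $1$ from the diagonal. We lift $G$ to kernels $G_{ij}(x,y)\in\mathrm{End}\,V$ on $\H\times\H$, and set $K_{ij}=G_{ij}-\delta_{ij}G^0$. Then
\begin{equation}\label{source}
(\Delta_x-z)G_{ij}(x,y)=\frac1{q(z)}\sum_{\phi(\gamma)j=i}q(x,\gamma y)\rho(\gamma),\qquad(\Delta_x-z)K_{ii}=O(\nu_i),
\end{equation}
\begin{equation}\label{ward}
\avg_i|G_{ij}(x,y)|^2\lesssim\frac{1+|G_{jj}(y,y)|}M,\qquad\Big|\avg_iG_{ij}(x,y)\Big|\lesssim\frac1M .
\end{equation}
The same statements hold in the other variable. The first bound in \eqref{ward} follows from $\Im\cR=\Im z\,\cR^*\cR$, the inequality $0\le q\le C$ on the spectrum, and elliptic regularity. The second holds because $\sum_iG_{ij}$ is the corresponding kernel on $X$.

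Put $\|K\|_D^2=\int\avg_i|K_{ii}(go,ga_Do)|^2dg$. If $\lambda_1(Y_n)\ge c$ and $|G|\lesssim1$, then mixing and \eqref{ward} give
\begin{equation}\label{far}
\|K\|_D\lesssim M^{-1/2}\qquad(D\ge D_0).
\end{equation}

\subsection{Waves from a half-plane}
Let $(t,u)$ be Fermi coordinates along the geodesic $a_to$, with $u>0$ on the right. Let $\chi_+(u)$ be smooth, equal to $0$ for $u\le3$ and to $1$ for $u\ge4$, and let $\chi_-(u)=\chi_+(-u)$. Define
$$f_x^\pm=(\Delta-z)(\chi_\pm\cR^0\delta_x)=\chi_\pm(x)\delta_x+[\Delta,\chi_\pm]\cR^0\delta_x .$$
These are measures of bounded mass. The last term lives in a strip, and its density at $w$ is $O(e^{-\Re s\,d(x,w)})$ away from $x$. The key property is that $\cR^0f_x^\pm$ vanishes on $|u|\le3$. We write $\langle f,Cf'\rangle=\iint C\,df\,df'$.

\begin{lem}\label{crofton}
Let $x$ be on the left, at distance $\varrho\ge1$ from the geodesic, and let $f_\omega$ be $f_x^+$ rotated about $x$ by the angle $\omega$. If $v$ and $(\Delta-z)v$ are bounded and smooth, then
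$$v(x)=m_\varrho^{-1}\avg_\omega\langle f_\omega,v\rangle+\int k(d(x,w))\,(\Delta-z)v(w)\,dw .$$
Here $m_\varrho=\frac2\pi e^{-\varrho}(1+O(e^{-\varrho}))$. The kernel $k$ equals $\cR^0$ for $d\le\varrho$, and $k(d)=O(e^{\varrho-3d/2})$ for $d\ge\varrho$.
\end{lem}
\begin{proof}
In polar coordinates about $x$,
$$\sinh u=\cosh\varrho\sinh d\cos\omega-\sinh\varrho\cosh d .$$
So the mean $m(d)$ of $\chi_+$ on the circle of radius $d$ vanishes for $d\le\varrho$. For $d\ge\varrho$ it equals $m_\varrho(1+O(e^{\varrho-d}))$, where $m_\varrho=\pi^{-1}\arccos\tanh\varrho$. Put $k=(1-m/m_\varrho)\cR^0$, which is integrable. Then $(\Delta-z)k=\delta_x-m_\varrho^{-1}\avg f_\omega$.
\end{proof}

The next lemma says that a kernel is determined, up to a spherical function, by its correlations between opposite half-planes. Let $\pi$ be a unitary representation of $\Gamma$ with a gap. Let $C(x,y)$ be a smooth vector valued function with $C(\gamma x,\gamma y)=\pi(\gamma)C(x,y)$. Assume that $C$, $(\Delta_x-z)C$ and $(\Delta_y-z')C$ are $O(n^{10})$. For an expression formed from $C$, let $\|\cdot\|$ be the $L^2(\Gamma\backslash\G)$ norm of the same expression formed from $C(g\,\cdot,g\,\cdot)$.

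\begin{lem}\label{stab}
Let $n^{-2}\le\epsilon\le1$ and $\Lambda\ge n^{-2}$. Suppose that for $d(x,y)\le\ell$,
$$\|C(x,y)\|\le\Lambda,\qquad\|(\Delta_x-z)C(x,y)\|+\|(\Delta_y-z')C(x,y)\|\le\epsilon\Lambda,$$
and that $\|\langle f_x^-,Cf_y'^+\rangle\|\le\epsilon\Lambda$ for all marks $x,y$. Then for $d(x,y)\le2D_0$ the following hold.
\begin{enumerate}
\item If $s=s'$, then $\|C(x,y)\|=O(\epsilon^c\Lambda)$.
\item If $\Re s,\Re s'\le2/3$, then $\|C(x,y)-\Phi_{s'}(x,y)w\|=O(\epsilon^c\Lambda)$ for an invariant vector $w$ independent of $x,y$.
\end{enumerate}
The same is true with the supremum over $g$ in place of the $L^2$ norm throughout.
\end{lem}
\begin{proof}
Let $D=d(x,y)$. Place the two points at $(0,\mp D/2)$. Then $\delta_x-f_x^-$ and $\delta_y-f_y'^+$ have mass $O(e^{-D/4})$, so in either norm
\begin{equation}\label{largeD}
\|C(x,y)\|=O(\epsilon+e^{-D/4})\Lambda .
\end{equation}
Let $\varrho=c_1\log(1/\epsilon)$ with $c_1$ small. We may assume that $\varrho$ is large. In case (2), $\Phi_{s'}=O(e^{-D/4})$, and $w$ will be $O(\Lambda)$. So \eqref{largeD} settles the range $D\ge c_2\varrho$, for any fixed small $c_2$.

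Let $D\le c_2\varrho$, take $x=o$, and use the $L^2$ norm. Apply Lemma \ref{crofton} in $x$. Let $g_\omega$ be the frame of the geodesic at distance $\varrho$ in the direction $\omega$. Relative to this geodesic, decompose
$$\delta_y=f_y'^++f_y'^-+(\Delta-z')\big((1-\chi_+-\chi_-)\cR'^0\delta_y\big).$$
A half-turn exchanges left and right. So the hypotheses show that the last two terms, and the term involving $k$, contribute $O(e^{C\varrho}\epsilon\Lambda)$.

In the frame $g_\omega$, the asymptotics of $\cR^0$ give
$$f_x^+=e^{-s\varrho}\big(f_\infty+O(e^{-\varrho})\big),\qquad f_y'^+=e^{-s'\varrho}P(y,\omega)^{s'}\big(f'_\infty+O(e^{2D-\varrho})\big).$$
Here $P$ is the Poisson kernel and $f_\infty=c(s)[\Delta,\chi_+](\cosh u\cosh t+\sinh u)^{-s}$. Both $f_\infty$ and the errors decay like $e^{-|t|/2}$ along the strip. Put $w_0(g)=\langle f_\infty,C(g\,\cdot,g\,\cdot)f'_\infty\rangle$. We have shown that
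$$C(gx,gy)=\tfrac\pi2e^{(1-s-s')\varrho}\avg_\omega P(y,\omega)^{s'}w_0(gg_\omega)+O(e^{CD-\varrho}+e^{C\varrho}\epsilon)\Lambda .$$

By elliptic regularity the first derivatives of $C$ have norm $O(\Lambda)$. A rotation of angle $\theta$ moves the part of the strip at time $t$ by $O(|\theta|e^{|t|})$, so it moves $w_0$ by $O(|\theta|^{1/2}\Lambda)$. Pair the average over $\omega$ with a unit vector. The result is a matrix coefficient, at distance $\varrho$, between $w_0$ and a vector smoothed over rotations by $P^{s'}$. By mixing,
\begin{equation}\label{smallD}
C(gx,gy)=\tfrac\pi2e^{(1-s-s')\varrho}\,\Phi_{s'}(x,y)\,\overline w_0+O(e^{CD-c\varrho}+e^{C\varrho}\epsilon)\Lambda,
\end{equation}
where $\overline w_0$ is the projection of $w_0$ on the invariant vectors. This proves (2).

If $s=s'$, replace $\varrho$ by $\varrho+\pi/(2|\Im s|)$. The main term is multiplied by a negative real number, so a convex combination of the two identities has no main term. This proves (1).

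In the supremum case, $g\mapsto C(gx,gy)$ has Lipschitz constant $O(e^D\Lambda)$ on the compact space $\Gamma\backslash\G$. For $D\le c_2\varrho$ the $L^2$ estimate therefore implies the uniform one, with a smaller $c$.
\end{proof}

Apply the proof of (1) to $C=\Phi_s$ with $\Re s=1/2$, $D=0$, and $\varrho$ a large constant. Since $\Phi_s(x,x)=1$, there are marks $x,y$ at bounded distance from $o$ such that
\begin{equation}\label{nonzero}
|\langle f_x^-,\Phi_sf_y^+\rangle|\ge c .
\end{equation}

\subsection{The effect of a switch}
Let $\xi$ be an admissible family with $p\lesssim1$. We call the $10$-neighborhoods of the skeletons the \emph{tubes}. Let $\cR^C$ be the resolvent of the disjoint union of the $2p$ cylinders. Near the tubes, $\cR-\cR^C$ solves the eigenvalue equation in each variable. Its derivatives are therefore controlled by its supremum, or by its $L^2$ norm, on slightly larger sets. We use this without further mention.

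For one switch, the blocks of $\cR-\cR^C$ are, up to negligible errors, the kernels $K_{ii}$, $K_{ij}$, $K_{ji}$, $K_{jj}$ at $(gx,gy)$, for lifts with $d(x,y)\le3\ell/4$. So we write $K=\cR-\cR^C$, with blocks $K_{11},K_{12},K_{21},K_{22}$. Let $|K|_\xi$ be its supremum on the tubes. We write $f_1^\pm,f_2^\pm$ for a source $f^\pm$ placed on the first or second cylinder of a switch.

Let $\sigma$ exchange partner cylinders, and let $\Pi=(1-\sigma)/2$. Let $\vartheta(u)$ be smooth, equal to $0$ for $u\le-1$ and to $1$ for $u\ge1$, with $\vartheta-\frac12$ odd. The unitary $U=e^{i\pi\vartheta\Pi}$ is $1$ on the left and $\sigma$ on the right. Multiplying by $U$ near the curves identifies the Laplacian of $\phi^\xi$ with $H+W$, where $W=U^{-1}[\Delta,U]$ is a first order operator supported in $|u|\le1$.

On the cylinders, $\Delta+W=U^{-1}\Delta U$. Hence
\begin{equation}\label{T}
U^{-1}\cR^CU=\cR^C-\cR^CT\cR^C,\qquad T:=W-WU^{-1}\cR^CUW .
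\end{equation}
For one switch $T=\Pi\otimes T_0$, where $T_0$ is defined in the same way from the scalar function $e^{i\pi\vartheta}$. Between solutions of the eigenvalue equation we may replace $T_0$ by $q(\Delta)T_0q(\Delta)/q(z)^2$. This has a smooth kernel, which is $O(e^{-|t-t'|/2})$ and is supported in $|u|,|u'|\le2$.

\begin{lem}\label{pert}
Suppose that $|K|_\xi\lesssim\delta$, and let $\bT=T-TKT+TKTKT-\cdots$. Then $|K^\xi|_\xi\lesssim|K|_\xi$, and
\begin{equation}\label{p1}
\langle f_1^-,K^\xi f_1^+\rangle=\langle f_1^-,(K-K\bT K)f_2^+\rangle .
\end{equation}
If $x,y$ lie outside the tubes, then on the tubes $\sup|G^\xi(\cdot,y)|\lesssim\sup|G(\cdot,y)|$, and
\begin{align}
G^\xi(x,y)&=G(x,y)-(G\bT G)(x,y),\label{p2}\\
\langle f_1^+,G^\xi(\cdot,y)\rangle&=\langle f_2^+,(G-K\bT G)(\cdot,y)\rangle .\label{p3}
\end{align}
Formula \eqref{p3} also holds with $f_1^-$ on both sides, and with the two variables exchanged.
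\end{lem}
\begin{proof}
The series converges because the tubes have area $\tO(1)$. We have $(1+W\cR^C)T=W$ and $(1+TK)\bT=T$, so $(1+W\cR)\bT=W$. Therefore
$$(H+W-z)^{-1}=\cR-\cR\bT\cR .$$
Substituting $\cR=\cR^C+K$ and subtracting \eqref{T} gives
\begin{equation}\label{p4}
U^{-1}K^\xi U=(1-\cR^CT)(K-K\bT K)(1-T\cR^C).
\end{equation}
Finally, $U$ fixes $f_1^-$ and exchanges $f_1^+$ with $f_2^+$, while $\cR^Cf^\pm$ vanishes on the support of $T$. All the statements follow.
\end{proof}

\section{A local law}

Put $\Psi=Q^{-1/10}$. For $z\in\mathcal D$ consider the following three bounds.
\begin{enumerate}
\item[(a)] $|G_{ij}(x,y)|\le\ell$ everywhere.
\item[(b)] $|K_{ij}(x,y)|\le\delta$ whenever $d(x,\gamma y)\ge R_0$ for all $\gamma\ne1$ with $\phi(\gamma)j=i$.
\item[(c)] $\|K\|_D\le\Psi$ for $0\le D\le\ell$.
\end{enumerate}
Note that (b) gives $|K|_\xi\lesssim\delta$ for every admissible family.

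\begin{propo}\label{local}
Let $\cG^*\subset\cG$ be the event on which {\rm(a), (b), (c)} hold for all $z\in\mathcal D$. Then $\mathbb P(\cG\setminus\cG^*)$ is negligible.
\end{propo}

At $\Re s=2$ the sum over images converges absolutely, and on $\cG$ the three bounds hold with halved right sides. All the quantities involved are $n^C$-Lipschitz in $s$. By continuity along a net, it suffices to fix $z$ and prove the following. \emph{Outside an event of negligible probability, if $\phi\in\cG$ satisfies {\rm(a), (b), (c)} at $z$, then it satisfies them with halved right sides.} Let $\mathcal H$ be the event that $\phi\in\cG$ satisfies them at $z$.

\subsection{Moments of averages over switches}\label{mom}
Let $p=\lceil\ell\rceil$. If $\phi\in\mathcal H$ and $\xi$ is an admissible family of $p$ switches, then $\phi^\xi$ has three properties. Its pair cover has a gap, by Lemma \ref{hardy}. By Lemma \ref{pert}, $|K^\xi|_\xi\lesssim\delta$ and $|G^\xi(y,y)|\lesssim1$ everywhere. Finally,
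\begin{equation}\label{trunc}
\big\|\min(1,|K^\xi|)\big\|_D\lesssim\Psi\qquad(D\le\ell).
\end{equation}
Indeed, the segments of length $D$ that meet a tube form a proportion $\tO(1/n)$. For the others, \eqref{p2} and \eqref{ward} show that $K^\xi-K$ has mean square $\tO(1/M)$.

We shall bound $\int h\,d\lambda$ for two choices of a function $0\le h\lesssim1$ and a measure $\lambda$ on switches of mass $1+o(1)$. In each case we declare some switches \emph{unusable}, and some switches to \emph{obstruct} others. A family with neither defect is called \emph{compatible}, and will be admissible. Let $\varkappa$ bound the measure of the unusable switches, and also the measure of those obstructing any given one. If $\int h\,d\lambda\ge Cp^2\varkappa\sup h$, a union bound for the measure $h\,d\lambda$ gives
\begin{equation}\label{compat}
\Big(\int h\,d\lambda\Big)^p\le4^p\int_{\rm compatible}\ \prod_{k}h(\xi_k)\,d\lambda^{\otimes p}.
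\end{equation}

We estimate the expectation of the right side on $\mathcal H$ by \eqref{inv}. That is, we fix the switched cover $\phi^\xi$, integrate over its switches, and use Lemma \ref{pert} to return to $\phi$. The resulting bounds involve the $L^2$ norm of $K^\xi(w,w')$, or of its transpose. Here $w$ is weighted by a source of bounded mass on the second tube of $\xi_k$. Call this norm $A_k$ when $w'$ ranges over the same tube. Call it $B_{kl}$ when $w'$ ranges over the tubes of $\xi_l$ other than that one.

In both applications the base frame has bounded density, and the second sheet is uniform given the first. By Lemma \ref{equi}, \eqref{trunc} and \eqref{ward},
$$\int A_k^2\,d\lambda(\xi_k)\lesssim\Psi^2,\qquad\int B_{kl}^2\,d\lambda(\xi_k)\lesssim\frac1M,\qquad A_k,B_{kl}\lesssim1,$$
uniformly in $\xi_l$ for $l\ne k$. In these integrals we insert cutoffs to $|K^\xi(w,w')|\le1$ and $|G^\xi(w',w')|\lesssim1$. They change nothing for families coming from $\mathcal H$.

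Expand $\prod_k(A_k+\sum_lB_{kl})$. Each term defines a directed graph, with an edge $k\to l$ for each factor $B_{kl}$ with $l\ne k$. Every vertex has at most one outgoing edge. In each cycle, bound one factor by its supremum. Then integrate, successively, the vertices with no incoming edge. At least half of the factors $B$ are integrated. The same argument applies to the squares, and we obtain
\begin{equation}\label{graph}
\begin{aligned}
\Big(\int\prod_k\Big(A_k+\sum_lB_{kl}\Big)d\lambda^{\otimes p}\Big)^{1/p}&\lesssim\Psi+M^{-1/4},\\
\Big(\int\prod_k\Big(\delta^2A_k^2+\sum_lB^2_{kl}\Big)d\lambda^{\otimes p}\Big)^{1/p}&\lesssim\delta^2\Psi^2+M^{-1/2}.
\end{aligned}
\end{equation}

\subsection{The mean square bound}
Fix marks $x,y$. Take $\lambda=\mu$ and $h=|\langle f_x^-,K_{11}f_y^+\rangle|^2$, and let compatible mean admissible. As in Lemma \ref{exit}, and because $\cN\le2e^{R_0}$, we have $\varkappa\lesssim e^{7R_0}/n$. By \eqref{p1},
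$$h(\xi_k)\lesssim\delta^2A_k^2+\sum_lB_{kl}^2 .$$
So \eqref{compat}, \eqref{graph} and Markov's inequality give $\int h\,d\mu\lesssim\delta^2\Psi^2$ on $\mathcal H$, outside an event of probability $2^{-p}$. A net of $e^{O(D_0)}$ points makes this uniform in the marks.

By Lemma \ref{equi} and \eqref{source}, the function $C=(K_{ii})_{i}$ satisfies the hypotheses of Lemma \ref{stab} with $\Lambda=\Psi$ and $\epsilon\lesssim\delta$. Thus $\|K\|_D\lesssim\delta^c\Psi$ for $D\le D_0$. Together with \eqref{far}, this improves (c).

\subsection{The pointwise bounds}
Fix points $[x,i]$ and $[y,j]$ of $X_n$. We use switches, without marks, whose first curve passes at distance about $R$ from $[x,i]$. Let $\varpi=O(e^{-R})$ be a smooth probability density on the rectangle $0\le t\le1$, $-R-1\le u\le-R$. Let $\lambda$ give the weight $n|X|\varpi(x_0)\,d\mu(\xi)$ to each pair $(\xi,x_0)$ with $\iota_1(x_0)=[x,i]$. Put
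$$h=e^{R/2}\,|\langle f^+_{x_0},G(\cdot,[y,j])\rangle|,$$
with the source on the first cylinder. By (a), $h\lesssim1$.

In the sense of Lemma \ref{equi}, the point $x_0$ has law $\varpi$, the direction $\omega$ from $x$ to the curve is uniform, and the second sheet is uniform. The base frame has bounded density. By \eqref{mult}, the first frame has density $\tO(e^{-R})$ with respect to the unnormalized Haar measure on the frames of $X_n$.

Let the \emph{segment} of a switch be the image under $\iota_1$ of the perpendicular from $x_0$ to the core. A switch is unusable if it is not admissible, if a tube contains $[y,j]$, or if one of its curves meets its segment before the endpoint. One switch obstructs another if their $2R_0$-neighborhoods meet, or if its curves meet the segment of the other. We claim that
\begin{equation}\label{kappa}
\varkappa\lesssim e^{7R_0-R}.
\end{equation}

Non-admissibility has measure $\tO(e^{6R_0-R}\cN+e^{7R_0}/n)$, by the density bound. Next, the curves meet a given unit ball with probability $\tO(e^{-R})$. This is clear for the second curve. Given $x_0$, the point of the first curve at time $t$ is uniform on a circle about $x$ of radius at least $R$. Cut that circle into arcs of length about $e^R$. Each arc has diameter at most $2R+O(1)$, so by \eqref{mult} it meets only $O(R)$ lifts of the ball, each in a set of bounded length. This deals with obstructions and with $[y,j]$.

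It remains to treat the first curve meeting its own segment, at time $t$. If $|t|\ge R$, fix $\omega$ up to $e^{-R}$. This fixes the segment up to a bounded distance, while the point at time $t$ still describes an arc of length at least $ce^R$. The preceding argument applies.

If $|t|\le R$, let $\mathfrak h$ be the half-plane to the right of the lifted curve. The lifted segment meets $\gamma\partial\mathfrak h$ for some $\gamma\in\Gamma_i\setminus\{1\}$ with $d(x,\gamma x)\le4R$. There are $O(R)$ such $\gamma$. For an admissible switch, $\partial\mathfrak h$ and $\gamma\partial\mathfrak h$ are disjoint. So either $\gamma^{-1}x\in\overline{\mathfrak h}$, or $\mathfrak h\subset\gamma\mathfrak h$. In the second case $\gamma$ has a fixed point in the arc at infinity of $\mathfrak h$. Each alternative confines $\omega$ to a set of measure $O(e^{-R})$. This proves \eqref{kappa}.

No segment of a compatible family is cut. Hence the family has the same weight $\lambda^{\otimes p}$ in $\phi^\xi$, relative to the same point. The labels of the two fixed points may change, which costs a harmless factor $n^2$. By \eqref{p3},
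$$h(\xi_k)\lesssim A_k+\sum_lB_{kl},$$
where we add to $B_{kk}$ the term with $G^\xi(w,[y,j])$, which obeys the same bounds. Since $\Psi+M^{-1/4}\le e^{-R}$, we conclude as before that $\int h\,d\lambda\lesssim e^{7R_0-R}$ on $\mathcal H$, outside an event of probability $2^{-p}$.

Now apply Lemma \ref{crofton} to $G_{ij}(\cdot,y)$, and average over $x_0$. By \eqref{source},
$$G_{ij}(x,y)=\sum_{\phi(\gamma)j=i}\widetilde k(d(x,\gamma y))\rho(\gamma)+\tO(e^{7R_0-R/2}),$$
where $\widetilde k$ is the average of $q(\Delta)k/q(z)$. A net makes this uniform in the two points. We have
$$\widetilde k(d)=O\big(e^{-d/2}\min(1,e^{R-d})\big),\qquad\widetilde k-G^0=O(e^{-R/2}).$$
The terms with $d>5R$ sum to $O(e^{-R})$, and there are $O(R)$ others. Thus $|G|=O(R)$ everywhere, and $|K|=O(Re^{-R_0/2})$ in the situation of (b). This improves (a) and (b), and Proposition \ref{local} is proved. \qed

\section{Proof of the main theorems}

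From now on $2Q\le M\le n/Q$, and $\E^*$ is expectation conditioned on $\cG^*$. Write $\av{J}=\E^*\int J(\phi,\xi)\,\beta\,d\mu$, where $\beta=1$ unless stated otherwise. Call $(\phi,\xi)$ \emph{regular} if $\xi$ is admissible and $\phi,\phi^\xi\in\cG^*$. By Lemma \ref{exit}, Proposition \ref{local} and \eqref{inv}, the other pairs have mass $\tO(Q^{1/5}/n)$, which is $\tO(\delta/M)$. So for $J\lesssim1$,
\begin{equation}\label{balance}
\av{J(\phi,\xi)}=\av{1_{\rm regular}\,J(\phi^\xi,\xi)}+\tO(\delta/M).
\end{equation}
After expressing the right side in terms of $\phi$, we remove the indicator at the same cost.

\subsection{Second moments}
Let $\overline K=\avg_iK_{ii}$.

\begin{lem}\label{second}
We have $\E^*\|K\|_D^2\lesssim1/M$ for $D\le\ell$, and $\av{|K|_\xi^2}\lesssim1/M$. For $D\le2D_0$,
$$\E^*\int|\overline K(go,ga_Do)|^2dg\lesssim Q^{-c}/M .$$
\end{lem}
\begin{proof}
Let $\Lambda^2=M^{-1}+\sup_{D\le\ell}\E^*\|K\|_D^2$. Lemma \ref{equi} and \eqref{ward} give $\av{|K|^2_\xi}\lesssim\Lambda^2$. For given marks, let $J_{ab}=\langle f^-,K_{ab}f^+\rangle$. By \eqref{p1},
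$$J_{11}^\xi=J_{12}+\tO(\delta|K|_\xi).$$
Hence \eqref{balance} and \eqref{ward} give $\av{|J_{11}|^2}\lesssim M^{-1}+\delta^2\Lambda^2$. Apply Lemma \ref{stab} to $(K_{ii})_i$, in the direct sum of the representations over $\phi\in\cG^*$. With \eqref{far}, it gives
$$\Lambda\le C\epsilon^c\Lambda+\tO(M^{-1/2}),\qquad\epsilon\lesssim\delta+M^{-1/2}\Lambda^{-1}.$$
Thus $\Lambda\lesssim M^{-1/2}$.

Next let $\overline J=\langle f^-,\overline Kf^+\rangle$, a function of $\phi$ and the base frame. A regular switch changes $\overline J$ by $\tO(1/M)$. Indeed, for a given pair of points, \eqref{p2} applies on all but $\tO(1)$ sheets, and we then use \eqref{ward}. Taking scalar products in $\mathrm{End}\,V$,
$$\av{|\overline J|^2}=\av{J_{11}\cdot\overline J}=\av{J_{12}\cdot\overline J}+\tO(\delta/M)=\tO(\delta/M).$$
In the last step we averaged over the second sheet and used \eqref{ward}. Now apply Lemma \ref{stab} to $\overline K$, with $\epsilon\lesssim\delta$.
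\end{proof}

If $\tr\rho$ is real, let $\Omega$ be a unitary matrix spanning the invariants of $\rho\otimes\rho$. Otherwise there are no invariants, and we put $\Omega=0$.

\begin{lem}\label{two}
Let $F$ be a bounded function on $\cG^*$ that changes by $\tO(\delta)$ under a regular switch. Let $x,x',y,y'$ be within $2D_0$ of $o$, with $d(x,x')\le2D_0$. Put
$$\Xi=\frac{\E^*F}{n|X|}\,\Phi_{s'}(x,x')\,(G^0G'^0)(y,y').$$
Then, with errors $\tO(Q^{-c}/\min(M,M'))$, the matrix entries satisfy
\begin{align*}
\E^*\Big[F\avg_{i,j}G_{ij}(x,y)_{ab}\,G'_{ji}(y',x')_{cd}\Big]&\approx\delta_{ad}\,\delta_{bc}\,\Xi/N,\\
\E^*\Big[F\avg_{i,j}G_{ij}(x,y)_{ab}\,G'_{ij}(x',y')_{cd}\Big]&\approx\Omega_{ac}\,\overline{\Omega}_{bd}\,\Xi/N .
\end{align*}
\end{lem}
\begin{proof}
Write $M_1=\min(M,M')$. Fix $y,y'$, and let $C(x,x')$ be either left side. It is equivariant for a multiple of $\rho\otimes\overline\rho$ in the first case, and of $\rho\otimes\rho$ in the second. By \eqref{ward}, $C\lesssim1/M_1$. By \eqref{source}, it solves both eigenvalue equations up to $\tO(1/n)$.

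To bound $\langle f^-,C(g\,\cdot,g\,\cdot)f'^+\rangle$, take $g$ in a fundamental domain. Use \eqref{balance} with $\beta$ concentrated within $e^{-\ell^{0.8}}$ of $g$. For all but $\tO(1)$ sheets $j$, the paths from the labelling point to $y$ and $y'$ avoid the tubes. On these sheets \eqref{p3} moves $f'^+$ to the second cylinder and leaves $f^-$ on the first. By \eqref{ward}, the terms containing $K\bT G$ and the change of $F$ contribute $\tO(\delta/M_1)$ after averaging over $j$. In the main term, the two factors depend on different sheets of the switch. By \eqref{ward} its average is $\tO(M_1^{-2}+n^{-1})$.

The uniform version of Lemma \ref{stab}(2) now gives
$$C(x,x')=\Phi_{s'}(x,x')\,w+\tO(Q^{-c}/M_1).$$
To find $w$, put $x=x'$, project on the invariants, and integrate over $X$. In the first case this gives
$$\frac{\delta_{ad}}{Nn|X|}\,\E^*\Big[F\avg_j(G'G)_{jj}(y',y)_{cb}\Big].$$
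In the second case use $G_{ij}(x,y)^t\,\overline\Omega=\overline\Omega\,G_{ji}(y,x)$. We get the same expression with $\Omega_{ac}$ and $(\overline\Omega(GG')_{jj}(y,y'))_{bd}$.

The resolvent identity gives
$$GG'-G^0G'^0=\frac{q(\Delta)}{q(z)q(z')}\,\frac{q(z)K-q(z')K'}{z-z'} .$$
By (b), this is $\tO(n\delta/M_1)$. Here we use Cauchy's estimate if $z$ and $z'$ are close and in the same half-plane. The sheets on which (b) does not apply have expected proportion $\tO(e^{2R_0}/n)$ by Lemma \ref{fix}, and on them we use (a).
\end{proof}

\subsection{The variation of a linear statistic}
Let $Q\le L\le n/Q^2$ and $M_0=n/L$. Let $f$ be real, supported in a fixed compact subset of the interior of $\{\frac14+r^2:r\in I\}$, with
\begin{equation}\label{class}
\int|f^{(k)}|\le CL^{k-1}\qquad(0\le k\le8).
\end{equation}
Define
$$S=S(f)=\sum_jf(\lambda_j)-N(n-1)|X|\,f(\Delta_\H)(o,o),$$
$$Z(z)=\Tr_{\rm new}G-N(n-1)|X|\,G^0(o,o).$$
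Let $\widetilde f(E+i\eta)=\zeta(L\eta)\sum_{k\le6}f^{(k)}(E)(i\eta)^k/k!$, where $\zeta\in C_c^\infty(-1,1)$ equals $1$ near $0$. Then
\begin{equation}\label{HS}
\int|\bar\partial\widetilde f|\,dE\le C(L|\eta|)^6,\qquad\int|\partial\bar\partial\widetilde f|\,dE\le CL(L|\eta|)^5,
\end{equation}
and the Helffer--Sj\"ostrand formula reads $S=\frac1\pi\int\bar\partial\widetilde f(z)Z(z)\,d^2z$.

Put $\eta_*=2Q/n$, and let $\int^*$ denote integration over $|\Im z|\ge\eta_*$. For $0<\eta\le\eta_*$ and real $\lambda$,
\begin{equation}\label{mono}
\Big|\frac1{\lambda-E-i\eta}-\frac1{\lambda-E-i\eta_*}\Big|\le\frac{\eta_*}\eta\,\Im\frac1{\lambda-E-i\eta_*}.
\end{equation}
With (a), this gives $Z\lesssim Q/|\eta|$ below height $\eta_*$. Hence, on $\cG^*$,
\begin{equation}\label{SZ}
S=\frac1\pi\int^*\bar\partial\widetilde f(z)Z(z)\,d^2z+\tO(Q^{-5}).
\end{equation}

\begin{lem}\label{var}
For a regular pair,
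$$S^\xi-S=\frac1\pi\int^*\partial\bar\partial\widetilde f(z')\Big(\Tr(T'K')+\tO(|K'|_\xi^2)\Big)d^2z'+\tO(M_0^{-3}).$$
In particular $S^\xi-S\lesssim\delta$, and its mean square is $\tO(1/M_0)$.
\end{lem}
\begin{proof}
For $0\le\theta\le1$, define $W_\theta$ and $T_\theta$ from $U_\theta=e^{i\pi\theta\vartheta\Pi}$. Then
$$S^\xi-S=\int_0^1\Tr\big(\dot W_\theta\,\tfrac{df}{d\lambda}(H+W_\theta)\big)\,d\theta .$$
On the cylinders the integrand is a multiple of $\Tr([\Delta,\vartheta]\frac{df}{d\lambda}(\Delta))$, which vanishes by the reflection $u\mapsto-u$. Subtract it, and apply the Helffer--Sj\"ostrand formula with the extension $\partial\widetilde f$. The integrand becomes $\frac1\pi\int\partial\bar\partial\widetilde f\,\Tr(\dot W_\theta K_\theta)$, where $K_\theta$ is the difference of the two perturbed resolvents.

Above height $\eta_*$, formula \eqref{p4} applies to $K_\theta$. Since
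$$\dot T_\theta=(1-T_\theta\cR^C)\dot W_\theta(1-\cR^CT_\theta),$$
it gives $\Tr(\dot W_\theta K_\theta)=\Tr(\dot T_\theta K)+\tO(|K|^2_\xi)$, which we integrate in $\theta$. Below that height, \eqref{mono} for $H+W_\theta$ and elliptic regularity give $K_\theta\lesssim\eta_*/|\eta|$ near the curves. By \eqref{HS}, this region contributes $\tO((L\eta_*)^6)=\tO(M_0^{-3})$. The last statement follows from Lemma \ref{second} and \eqref{HS}.
\end{proof}

\subsection{The loop equation}
Let $\kappa=2$ if $\tr\rho$ is real, and $\kappa=1$ otherwise.

\begin{propo}\label{loop}
Let $\Theta$ be bounded with two bounded derivatives, and let $2Q\le M\le M_0$. Then
$$\E^*[Z(z)\Theta(S)]=\frac{\kappa\,\E^*[\dot\Theta(S)]}\pi\int^*_{\Im z\,\Im z'<0}\frac{\partial\bar\partial\widetilde f(z')}{z-z'}\,d^2z'+\tO\Big(\frac{Q^{-c}}{|\Im z|}\Big).$$
\end{propo}
\begin{proof}
Let $E=\Re z$. Choose marks as in \eqref{nonzero}, for the boundary value at $E$ on the side of $z$, and call the quantity there $b$. Apply \eqref{balance} to $\Theta(S)\tr\langle f^-,K_{11}f^+\rangle$. Expand the right side using \eqref{p1} and Taylor's formula. By Lemmas \ref{second} and \ref{var}, all terms of degree three or more are $\tO(\delta/M)$. Thus
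\begin{equation}\label{SD}
\begin{aligned}
&\av{\Theta(S)\tr\langle f^-,(K_{11}-K_{12})f^+\rangle}\\
&\quad=-\tfrac12\av{\Theta(S)\tr\langle f^-,(K_{11}-K_{12})T_0(K_{12}-K_{22})f^+\rangle}\\
&\qquad+\frac1\pi\int^*\partial\bar\partial\widetilde f(z')\,\mathcal C(z')\,d^2z'+\tO(\delta/M),
\end{aligned}
\end{equation}
where
$$\mathcal C(z')=\tfrac12\av{\dot\Theta(S)\tr\langle f^-,K_{12}f^+\rangle\,\Tr T_0'(K'_{11}+K'_{22}-K'_{12}-K'_{21})}.$$

\smallskip\noindent\emph{The left side.}
Let $\mathcal K(x,y)$ be the mean of $\tr(K_{ii}-K_{ij})(gx,gy)$ over $g$ and $i\ne j$. It is radial. By \eqref{source}, $(\Delta-z)\mathcal K=O(e^{R_0}/n)$ up to distance $\ell$. Variation of constants in the radial equation gives
$$\mathcal K=\mathcal K(o,o)\,\Phi_s+\tO(e^{R_0}/n)$$
in this range. Since $\sum_iG_{ij}$ is the kernel on $X$, we have exactly $\mathcal K(o,o)=Z(z)/((n-1)|X|)$. By Lemma \ref{equi}, the left side of \eqref{SD} is
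\begin{equation}\label{lhs}
\frac{b+O(1/Q)}{(n-1)|X|}\,\E^*[Z(z)\Theta(S)]+\tO(\delta/M).
\end{equation}

\smallskip\noindent\emph{The small terms on the right.}
Each term is an integral of a product of two kernels, involving four points. Two of the points are weighted by $f^\pm$, and may be taken within $(\log n)^2$ of $o$. The other two are weighted by $T_0$ or $T_0'$, and may be taken within $(\log n)^2$ of some $a_to$ with $|t|\le\tau/2$. For each $t$, Lemma \ref{equi} replaces $\mu$ by the mean over frames.

Suppose that one of the two sheets occurs in only one of the four positions. Averaging over it gives $\tO(1/M_1)$ by \eqref{ward}, where $M_1=\min(M,M')$. The other kernel has mean size $\tO(M_1^{-1/2})$, so the term is $\tO(M_1^{-3/2})$. When $|t|\ge D_0$, mixing on $Y_n$ makes the sheets at times $0$ and $t$ independent, and this bound applies to every term.

For $|t|\le D_0$, the first term on the right of \eqref{SD} leaves $K_{11}T_0K_{22}$ and $K_{12}T_0K_{12}$. The former averages to $\overline KT_0\overline K+\tO(1/n)$, and is $\tO(Q^{-c}/M)$ by Lemma \ref{second}. The latter obeys the same bound by Lemma \ref{two} with $z'=z$, since the kernel of $G^0G^0$ is bounded.

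\smallskip\noindent\emph{The main term.}
In $\mathcal C(z')$ we are left with $K'_{21}$ and $K'_{12}$. We have $\frac1N\sum_{a,c}\delta_{ac}=1$ and $\frac1N\sum_{a,c}|\Omega_{ac}|^2=\kappa-1$. So Lemma \ref{two} gives
$$\mathcal C(z')=-\frac{\E^*[\dot\Theta(S)]}{2n|X|}\big\langle f^-,\Phi_{s'}\big(T_0'+(\kappa-1)T_0'^{\,t}\big)G^0G'^0f^+\big\rangle+\tO\Big(\frac{Q^{-c}}{M_1}\Big),$$
where all operators now act on $\H$. If $z,z'$ are in the same half-plane, or if $|z-z'|\ge Q^{-1/2}$, then $G^0G'^0=O(Q^{1/2})$. The main term is then absorbed in the error.

Otherwise, multiply by $z-z'$ and replace $z,z'$ by the two boundary values at $E$. This changes the bracket by $\tO(Q^{-1/2})$. The kernel $(z-z')G^0G'^0$ becomes
$$\cR^0-\cR'^0=\varsigma\,\Phi,$$
where $\Phi$ is the spherical function at $E$ and $\varsigma\ne0$ is proportional to the Plancherel density. Recall that $\cR^0f^\pm$ vanishes on the support of $T_0'$, and that $\langle f^-,\cR^0f^+\rangle=0$. Also $e^{i\pi\vartheta}$ equals $1$ on the left and $-1$ on the right. By \eqref{T},
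$$\varsigma^2\langle f^-,\Phi T_0'\Phi f^+\rangle=\langle f^-,\cR'^0T_0'\cR'^0f^+\rangle=2\langle f^-,\cR'^0f^+\rangle=-2\varsigma b .$$
The transpose $T_0'^{\,t}$ corresponds to $e^{-i\pi\vartheta}$ and gives the same value. In all cases, therefore,
$$\mathcal C(z')=\frac{\kappa\,b\,\E^*[\dot\Theta(S)]}{n|X|\,(z-z')}\,1_{\Im z\,\Im z'<0}+\tO(Q^{-c}/M_1).$$
By \eqref{HS}, the errors integrate to $\tO(Q^{-c}/M)$. Compare with \eqref{lhs} and divide by $b$.
\end{proof}

\subsection{Conclusion}
Insert Proposition \ref{loop} into \eqref{SZ}. By \eqref{HS}, the errors integrate to $\tO(Q^{-c})$, and the restriction to heights above $\eta_*$ can be dropped. For $\Im z>0>\Im z'$, write
$$\frac1{z-z'}=-i\int_0^\infty e^{ik(z-z')}dk .$$
Stokes' formula gives
$$\frac1\pi\int_{\Im z>0}\bar\partial\widetilde f\,e^{ikz}\,d^2z=-i\widehat f(-k),\qquad
\frac1\pi\int_{\Im z'<0}\partial\bar\partial\widetilde f\,e^{-ikz'}\,d^2z'=-k\widehat f(k).$$
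So this pair of half-planes contributes $\int_0^\infty k|\widehat f(k)|^2dk$, and the opposite pair contributes the same amount. We have proved, uniformly for $f$ satisfying \eqref{class}, that
\begin{equation}\label{stein}
\E^*[S\,\Theta(S)]=\kappa\,\Sigma^2_{\rm GUE}(f)\,\E^*[\dot\Theta(S)]+\tO(Q^{-c}).
\end{equation}
We now fix $A$ so large that all the errors above tend to zero.

\begin{proof}[Proof of Theorem \ref{main}]
For real $t_1,\dots,t_m$, take
$$f(\tfrac14+r^2)=\sum_lt_l\,\psi(L(r-\alpha_l)).$$
If $\psi$ is a Schwartz function and $L\ge n^\epsilon$, multiply $f$ by a fixed cutoff equal to $1$ near the energies concerned. The change is negligible, because there are $O(n(1+\lambda))$ eigenvalues below $\lambda$. In either case \eqref{class} holds. Rescaling in the formula
$$\Sigma^2_{\rm GUE}(f)=\frac1{4\pi^2}\iint\Big(\frac{f(x)-f(y)}{x-y}\Big)^2dx\,dy$$
shows that $\kappa\,\Sigma^2_{\rm GUE}(f)$ tends to $v=\Sigma_\rho^2(\psi)\sum_lt_l^2$.

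Apply \eqref{stein} with $\Theta(x)=e^{ikx}$. The function $\varphi(k)=\E^*e^{ikS}$ then satisfies $\dot\varphi(k)=-vk\varphi(k)+o(1)$ locally uniformly. Hence $\varphi(k)\to e^{-vk^2/2}$. Since $\mathbb P(\cG^*)\to1$, the conditioning can be removed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Use Theorem \ref{main} with $m=1,2$, and dominated convergence. The mean of the energy average tends to $\E\,\Theta(Z)$, and its variance tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Taking $\Theta(x)=x/\sqrt{1+x^2}$ in \eqref{stein} gives $\E^*|S(f)|=O(1)$, uniformly for $f$ satisfying \eqref{class}. Use a partition of unity at scale $1/Q$, refined dyadically near the two endpoints down to scale $Q^2/n$. It places the indicator of the interval between two sums of $O(Q)$ such functions, whose Weyl terms differ by $O(Q^2)$. The remainder thus has expectation $O(Q^2)$ on $\cG^*$. It is at most $Q^3$ with probability tending to one.
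\end{proof}

\begin{thebibliography}{99}
\bibitem{BHY} R.~Bauerschmidt, J.~Huang and H.-T.~Yau. Local Kesten--McKay law for random regular graphs. \emph{Comm. Math. Phys.} 369, 2019.
\bibitem{Bau} G.~Baumslag. On generalised free products. \emph{Math. Z.} 78, 1962.
\bibitem{Berry} M.~V.~Berry. Semiclassical theory of spectral rigidity. \emph{Proc. Roy. Soc. London A} 400, 1985.
\bibitem{BGS} O.~Bohigas, M.-J.~Giannoni and C.~Schmit. Characterization of chaotic quantum spectra and universality of level fluctuation laws. \emph{Phys. Rev. Lett.} 52, 1984.
\bibitem{CGTV} C.-F.~Chen, J.~Garza-Vargas, J.~A.~Tropp and R.~van Handel. A new approach to strong convergence. arXiv:2405.16026.
\bibitem{HHW} Y.~He, J.~Huang and X.~Wang. Bulk universality of random regular graphs. arXiv:2610.08127.
\bibitem{HK} Y.~He and A.~Knowles. Mesoscopic eigenvalue statistics of Wigner matrices. \emph{Ann. Appl. Probab.} 27, 2017.
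\bibitem{HY} J.~Huang and H.-T.~Yau. Spectrum of random $d$-regular graphs up to the edge. \emph{Comm. Pure Appl. Math.} 77, 2024.
\bibitem{KT} E.~Kim and Z.~Tao. Polynomial bounds for eigenfunctions and eigenvalues on random covers of hyperbolic surfaces. arXiv:2603.01127.
\bibitem{LS} M.~W.~Liebeck and A.~Shalev. Fuchsian groups, coverings of Riemann surfaces, subgroup growth, random quotients and random walks. \emph{J. Algebra} 276, 2004.
\bibitem{LyS} R.~C.~Lyndon and M.~P.~Sch\"utzenberger. The equation $a^M=b^Nc^P$ in a free group. \emph{Michigan Math. J.} 9, 1962.
\bibitem{LP} A.~Lytova and L.~Pastur. Central limit theorem for linear eigenvalue statistics of random matrices with independent entries. \emph{Ann. Probab.} 37, 2009.
\bibitem{MP} M.~Magee and D.~Puder. The asymptotic statistics of random covering surfaces. \emph{Forum Math. Pi} 11, 2023.
\bibitem{MPvH} M.~Magee, D.~Puder and R.~van Handel. Strong convergence of uniformly random permutation representations of surface groups. arXiv:2504.08988.
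\bibitem{Maoz} Y.~Maoz. Smooth linear eigenvalue statistics on random covers of compact hyperbolic surfaces: a central limit theorem and almost sure RMT statistics. arXiv:2310.18663.
\bibitem{Margulis} G.~A.~Margulis. \emph{On some aspects of the theory of Anosov systems}. Springer, 2004.
\bibitem{Moy} J.~Moy. Spectral statistics of the Laplacian on random covers of a closed negatively curved surface. arXiv:2408.02808.
\bibitem{Naud} F.~Naud. Random covers of compact surfaces and smooth linear spectral statistics. arXiv:2209.07941.
\bibitem{Ratner} M.~Ratner. The rate of mixing for geodesic and horocycle flows. \emph{Ergodic Theory Dynam. Systems} 7, 1987.
\bibitem{Rudnick} Z.~Rudnick. GOE statistics on the moduli space of surfaces of large genus. \emph{Geom. Funct. Anal.} 33, 2023.
\bibitem{RW} Z.~Rudnick and I.~Wigman. On the central limit theorem for linear eigenvalue statistics on random surfaces of large genus. \emph{J. Anal. Math.} 151, 2023.
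\bibitem{Sunada} T.~Sunada. Unitary representations of fundamental groups and the spectrum of twisted Laplacians. \emph{Topology} 28, 1989.
\end{thebibliography}
\end{document}
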